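\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ls}{\lesssim}
\newcommand{\subs}{\subseteq}
\DeclareMathOperator{\supp}{supp}

\title{Angles and corners of simplices in thin subsets of Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact set $E\subs\R^d$ of Hausdorff dimension greater than $d/2+1$ contains every angle $\al\in(0,\pi)$. The exponent is optimal up to the additive constant; the previous one was $d-1$. For the right angle we obtain the exact threshold $d/2$ in every dimension. We also give an explicit exponent, independent of the shape, which guarantees a simplex with all the angles at one vertex prescribed.
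\end{abstract}

\maketitle

\section{Introduction.}

Geometric Ramsey theory asks how large a set must be before it is forced to contain a given finite configuration. For simplices in sets of positive density the basic result is due to Bourgain \cite{Bo}. With size measured by Hausdorff dimension, Iosevich and Liu \cite{IL} obtained equilateral triangles in $\R^d$, $d\geq4$, and Iosevich and Magyar \cite{IM} obtained similar copies of every non-degenerate simplex with $d$ vertices in $\R^d$. The threshold in \cite{IM} depends on the shape, lies very close to $d$, and is not explicit. Its authors raise the problem of finding explicit exponents, of the kind known over finite fields, and they locate the obstacle in the lower bound for the number of configurations.

\vskip.125in

The first instance of this problem is to prescribe one angle of a triangle. It is Question 1.1 of Harangi, Keleti, Kiss, Maga, M\'ath\'e, Mattila and Strenner \cite{HKK}. Let $C(d,\al)$ be the supremum of the dimensions of compact subsets of $\R^d$ in which no three points form the angle $\al$. It is shown in \cite{HKK} that, for $d\geq2$,
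\begin{equation}\label{old}
C(d,\al)\leq d-1\quad\text{for all }\al,\qquad\qquad C(d,\pi/2)\leq\lceil d/2\rceil .
\end{equation}
To our knowledge these have remained the best upper bounds. More is known if the angle is not prescribed exactly. The set of angles has positive measure above dimension $(d+1)/2$ \cite{IMP}, and \cite{HKK,Mathe} contain results on angles close to a given one. Like Falconer's distance conjecture, recently proved in \cite{OAI}, such statements do not guarantee any particular value.

\vskip.125in

On the negative side, Falconer \cite{Fa92} and Maga \cite{Maga} constructed planar sets of dimension $2$ without similar copies of a given triangle. M\'ath\'e \cite{Mathe} proved that $C(d,\pi/2)\geq d/2$, that $C(d,\al)\geq d/4$ when $\cos^2\al$ is rational, and that $C(d,\al)\geq d/8$ for all $\al$. Harangi \cite{Ha} showed that for most $\al$ a set of dimension $c(\al)d$ can even avoid a neighborhood of $\al$.

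\vskip.125in

Our aim is to show that dimension $d/2+1$ forces all angles at once, and that $C(d,\pi/2)=d/2$ for every $d$. We also extend the first result to the corners of higher dimensional simplices. The lower bound in \cite{IM} comes from a density theorem, which is useful only for sets of nearly full dimension. We replace it by the positive definiteness of the difference measure, a Fourier form of the pigeonhole principle related to the Cauchy--Schwarz argument of \cite{GIM}. This gives information on the directions determined by all pairs of points. A separation argument then transfers that information to the directions seen from a single point. High frequencies are treated in the manner of Mattila and Sj\"olin \cite{MS}. For the right angle we also use the radial projection theorem of Ren \cite{Ren}.

\section{Main results.}

We write $\dim$ for Hausdorff dimension and assume throughout that $d\geq2$.

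\begin{thm}\label{T1}
Let $E\subs\R^d$ be compact. Every $z\in E$, outside a set of dimension at most $d/2+1$, has the following property: for each $\al\in(0,\pi)$ there are $x,y\in E\setminus\{z\}$ such that the angle between $x-z$ and $y-z$ equals $\al$. In particular,
\[C(d,\al)\leq \frac d2+1\qquad\text{for all }\ 0<\al<\pi.\]
\end{thm}

\begin{remark}
By M\'ath\'e's example, the least dimension that forces every angle now lies between $d/2$ and $d/2+1$. The angles $0$ and $\pi$ have to be excluded, as the sphere shows. The theorem improves the first bound in \eqref{old} for $d\geq5$. We do not know whether the additive constant can be removed, and we do not determine $C(d,\al)$ for any individual $\al\neq\pi/2$.
\end{remark}

Let $V=\{v_0,\ldots,v_k\}\subs\R^d$ be a non-degenerate simplex, so that the edges $v_i-v_0$ are linearly independent. We say that $E$ \emph{contains the corner of $V$ at $z\in E$} if there are $U\in O(d)$ and $\la_1,\ldots,\la_k>0$ with
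\[z+\la_i\,U(v_i-v_0)\in E,\qquad 1\leq i\leq k.\]
These points and $z$ form a simplex whose $\binom k2$ angles at $z$ are those of $V$ at $v_0$. Theorem \ref{T1} treats the case $k=2$.

\begin{thm}\label{T2}
Let $k\geq3$ and let $E\subs\R^d$ be compact. For all $z\in E$ outside a set of dimension at most
\[\Big(1-\frac1k\Big)d+2^{k-1},\]
the set $E$ contains at $z$ the corner of every non-degenerate simplex with $k+1$ vertices.
\end{thm}

The exponent is less than $d$ once $d>k2^{k-1}$. Neither theorem involves the eccentricity of the simplex.

\begin{remark}
No exponent below $d$ can be independent of the shape if one also requires $\la_1=\dots=\la_k$. This follows from a known use of Behrend's example \cite{Beh}; compare \cite{FSY}. Let $B\subs\{0,\ldots,N-1\}$ have $N^{1-o(1)}$ elements and no non-trivial three-term progression, and let $K$ be the attractor of the maps $x\mapsto(6b+x)/6N$, $b\in B$. Looking at the first digit at which three points of $K$ do not all agree, one finds that $|x+z-2y|\geq\frac2{3N}|x-z|$ on $K$. The same inequality then holds on $K^d$. So $K^d$, which has dimension $d-o(1)$, contains no similar copy of a sufficiently flat isosceles triangle.
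\end{remark}

For the right angle we close the gap that \eqref{old} leaves in odd dimensions.

\begin{thm}\label{T3}
Every compact set $E\subs\R^d$ with $\dim E>d/2$ contains three points forming a right angle. Hence $C(d,\pi/2)=d/2$ for all $d\geq2$.
\end{thm}

\section{Proof of Theorem \ref{T1}.}

Let $S$ be the unit sphere of $\R^d$ and $\si$ its normalized surface measure. Balls are closed, and $\wh\mu(\xi)=\int e^{-2\pi ix\cdot\xi}d\mu(x)$. Implicit constants may depend on $d$ and on the fixed exponents and Frostman constants, but not on the measures themselves.

We begin with the normalization of \cite[Lemma 1]{IM}, attributed there to Petridis.

\begin{lemma}\label{Lnorm}
Let $F\subs\R^d$ be a Borel set with $\dim F>s>0$. After a translation and a dilation of $F$, there is a probability measure $\mu$ with $\supp\mu\subs F\cap B(0,1)$ and
\begin{equation}\label{frost}
\mu(B(x,r))\leq2r^s\qquad\text{for all }x\in\R^d,\ r>0.
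\end{equation}
\end{lemma}

\begin{proof}
By Frostman's lemma \cite[Theorem 8.8]{Mattila} there is a measure $\mu_0$, supported on a compact subset of $F$, for which $K=\sup_{x,r}r^{-s}\mu_0(B(x,r))$ is positive and finite. Choose a ball $B$ of radius $\rho$ with $\mu_0(B)\geq K\rho^s/2$. Restrict $\mu_0$ to $B$, divide by $\mu_0(B)$, and map $B$ onto $B(0,1)$.
\end{proof}

For a compact set $E$ and $z\in E$ put $\pi_z(y)=(y-z)/|y-z|$ and
\[D_{z,n}=\pi_z\{y\in E:\ |y-z|\geq1/n\},\qquad D_z=\bigcup_{n\geq1}D_{z,n}.\]
Let $\F(t,C)$ be the set of probability measures $\nu$ on $S$ with $\nu(B(u,r))\leq Cr^t$ for all $u$ and $r$. It is convex and weakly compact. Let $\F_z(t,C)$ be the convex subset of those $\nu$ which are supported on $D_{z,n}$ for some $n$. Translating and dilating $E$ together with $z$ changes neither $D_z$ nor $\F_z(t,C)$. If $z_j\to z$ and $u_j\in D_{z_j,n}$ tends to $u$, then $u\in D_{z,n}$. Therefore, for each $n$,
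\begin{equation}\label{graph}
\{(z,\nu)\in E\times\F(t,C):\ \supp\nu\subs D_{z,n}\}\quad\text{is compact.}
\end{equation}

For $0<p<d$ let $\cP_p$ be the set of probability measures $\tau$ on $S$ such that
\begin{equation}\label{pd}
\int_S\int_0^\infty f(ru)\,r^{p-1}\,dr\,d\tau(u)\geq0\qquad\text{for all Schwartz $f$ with }\wh f\geq0 .
\end{equation}
In other words, the homogeneous extension of $\tau$ to $\R^d$ is positive definite. The set $\cP_p$ is convex, weakly compact and invariant under $O(d)$.

The next lemma is the key step. It says that the directions seen from one typical point carry regular measures that are almost positive definite.

\begin{lemma}\label{Lsep}
Let $1<p<s<d$. There is $C_0=C_0(d,p,s)$ such that, for every compact $E\subs\R^d$ and all $z\in E$ outside a set of dimension at most $s$, the weak closure of $\F_z(s-1,C_0)$ meets $\cP_p$.
\end{lemma}

\begin{proof}
Let $\mu$ be a probability measure on $B(0,1)$ satisfying \eqref{frost}. For $z\in B(0,1)$ let $\nu_z$ be the image under $\pi_z$ of the measure $|y-z|^{-p}d\mu(y)$. Its mass satisfies $2^{-p}\leq\nu_z(S)\ls1$. For $\rho\leq1$, the points $y$ with $r/2<|y-z|\leq r$ and $\pi_z(y)\in B(u,\rho)$ are covered by $O(1/\rho)$ balls of radius $\rho r$. Summing over dyadic $r\leq2$ gives
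\[\nu_z(B(u,\rho))\ls\sum_r r^{-p}\rho^{-1}(\rho r)^s\ls\rho^{s-1}.\]
Let $\nu_{z,n}$ be the part of $\nu_z$ that comes from $|y-z|\geq1/n$. We can fix $C_0=C_0(d,p,s)$ so that $\nu_{z,n}/\nu_{z,n}(S)\in\F(s-1,C_0)$ for all sufficiently large $n$.

The average $\int\nu_z\,d\mu(z)$ is a positive multiple of an element of $\cP_p$. Indeed, after the substitution $r=\la|y-z|$, the left side of \eqref{pd} for this measure is
\[\int_0^\infty\!\!\iint f(\la(y-z))\,d\mu(y)\,d\mu(z)\,\la^{p-1}d\la=\int_0^\infty\!\!\int\wh f(\xi)\,|\wh\mu(\la\xi)|^2\,d\xi\,\la^{p-1}d\la\geq0 .\]
The use of Fubini's theorem is justified by $\nu_z(S)\ls1$.

Now write $\F_z=\F_z(s-1,C_0)$, and suppose that the closure of $\F_z$ misses $\cP_p$. By the Hahn--Banach theorem there is a continuous real function $g$ on $S$ with
\begin{equation}\label{sep}
\int g\,d\tau<0\quad\text{for all }\tau\in\cP_p,\qquad\qquad\int g\,d\nu>0\quad\text{for all }\nu\in\F_z .
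\end{equation}
(If $\F_z$ is empty, take $g=-1$.) Since we separate compact sets, $g$ can be chosen from a fixed countable dense family. It therefore suffices to fix $g$ satisfying the first condition in \eqref{sep}, and to show that the set $F$ of all $z\in E$ satisfying the second has dimension at most $s$.

By \eqref{graph} the set $E\setminus F$ is $\si$-compact, so $F$ is Borel. If $\dim F>s$, take the measure $\mu$ on $F$ given by Lemma \ref{Lnorm}, rescaling $E$ accordingly. For $z\in\supp\mu$ and large $n$, the normalization of $\nu_{z,n}$ belongs to $\F_z$. Hence $\int g\,d\nu_z\geq0$. Integrating in $d\mu(z)$ produces $\tau\in\cP_p$ with $\int g\,d\tau\geq0$, contrary to \eqref{sep}.
\end{proof}

For $u_1,\ldots,u_k\in S$ let $\Ga(u_1,\ldots,u_k)=(u_i\cdot u_j)_{i<j}$. For a measure $\nu$ on $S$ let $\Ga_\nu$ be the image of $\nu\times\dots\times\nu$ under $\Ga$. We prove the lower bound for general $k$, since it will be needed again in Section \ref{S5}.

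\begin{lemma}\label{Llow}
Suppose that there are linear maps $J_1,\ldots,J_k:\R^m\to\R^d$ such that $J_1y,\ldots,J_ky$ are orthonormal for every unit vector $y$. If $0<p<d$ and $k(d-p)<m$, then there is $c=c(d,k,m,p)>0$ such that
\[\Ga_\tau\geq c\,\Ga_\si\qquad\text{for all }\tau\in\cP_p.\]
\end{lemma}

\begin{proof}
Averaging $\tau$ over rotations against a continuous approximate identity on $O(d)$ preserves $\cP_p$, and the inequality passes to weak limits. So we may assume that $d\tau=h\,d\si$ with $h$ continuous. Since $\Ga$ and $\si$ are rotation invariant, it is enough to show that
\begin{equation}\label{orbit}
\Lambda:=\int_{O(d)}\prod_{i=1}^kh(Uu_i)\,dU\geq c\qquad\text{for all }u_1,\ldots,u_k\in S.
\end{equation}

Write $u_i=\sum_ja_{ij}e_j$ with $e_1,\ldots,e_k$ orthonormal, and put $g_i=\sum_ja_{ij}J_j$. Then $g_iy\cdot g_jy=(u_i\cdot u_j)|y|^2$. Thus each $g_i$ is an isometric embedding, and for $|y|=1$ the tuple $(g_iy)_i$ is an orthogonal image of $(u_i)_i$. Let $\phi(x)=|x|^{p-d}h(x/|x|)$. By homogeneity,
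\begin{equation}\label{polar}
\int_{O(d)}\int_{\R^m}\prod_{i=1}^k\phi(Ug_iy)\,e^{-\pi|y|^2}dy\,dU=\Lambda\int_{\R^m}|y|^{-k(d-p)}e^{-\pi|y|^2}dy .
\end{equation}
The last integral is finite because $k(d-p)<m$.

Let $\phi_\eps$ be the convolution of $\phi$ with $\eps^{-d}e^{-\pi|x/\eps|^2}$. By \eqref{pd} it is a continuous positive definite function, so by Bochner's theorem $\phi_\eps=\wh{\omega_\eps}$ for a finite positive measure $\omega_\eps$. Using $|\sum_ig_i^TU^T\xi_i|^2\leq k\sum_i|\xi_i|^2$, we get for every $U$
\begin{align*}
\int_{\R^m}\prod_{i=1}^k\phi_\eps(Ug_iy)\,e^{-\pi|y|^2}dy
&=\int e^{-\pi|\sum_ig_i^TU^T\xi_i|^2}\,d\omega_\eps(\xi_1)\cdots d\omega_\eps(\xi_k)\\
&\geq\Big(\int e^{-\pi k|\xi|^2}d\omega_\eps(\xi)\Big)^k\\
&=\Big(k^{-d/2}\int\phi_\eps(x)\,e^{-\pi|x|^2/k}dx\Big)^k.
\end{align*}
We have $0\leq\phi_\eps(x)\ls\|h\|_\infty|x|^{p-d}$ uniformly in $\eps$, and $\phi_\eps\to\phi$ away from the origin. So we may let $\eps\to0$ on both sides by dominated convergence. As $\int h\,d\si=1$, the right side tends to a positive constant depending only on $d,k,p$. Together with \eqref{polar} this proves \eqref{orbit}.
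\end{proof}

The high frequency estimate is a spherical version of the argument in \cite{MS}.

\begin{lemma}\label{Lcont}
Let $k=2$, $d\geq3$ and $d/2<t\leq d-1$. For $\nu\in\F(t,C)$ the measure $\Ga_\nu$ has a continuous density $\rho_\nu$ on $(-1,1)$. For each $x\in(-1,1)$ the map $\nu\mapsto\rho_\nu(x)$ is weakly continuous on $\F(t,C)$.
\end{lemma}

\begin{proof}
Let $\nu_\ell$ be the projection of $\nu$ to the spherical harmonics of degree $\ell$, and let $\|\cdot\|$ be the norm of $L^2(\si)$. For $L\geq2$ and $r=1-1/L$, the expansion of the Poisson kernel gives
\begin{equation}\label{poisson}
\sum_{\ell\leq L}\|\nu_\ell\|^2\ls\sum_{\ell\geq0}r^\ell\|\nu_\ell\|^2=\iint\frac{1-r^2}{|u-rv|^d}\,d\nu(u)\,d\nu(v)\ls L^{d-1-t}.
\end{equation}
Let $P_\ell$ be the Gegenbauer polynomials of index $(d-2)/2$, normalized by $P_\ell(1)=1$. They satisfy $|P_\ell(x)|\ls(1+\ell)^{-(d-2)/2}$ uniformly on compact subsets of $(-1,1)$; see \cite[Theorem 8.21.8]{Sz}. The measure $\Ga_\si$ has the density $\rho_\si(x)=c_d(1-x^2)^{(d-3)/2}$. By the Funk--Hecke formula, for $f\in C_c^\infty(-1,1)$,
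\[\iint f(u\cdot v)\,d\nu(u)\,d\nu(v)=\sum_\ell\|\nu_\ell\|^2\int f(x)P_\ell(x)\rho_\si(x)\,dx.\]
By \eqref{poisson}, the terms with $L/2<\ell\leq L$ contribute $O(L^{d/2-t})$ to the series
\[\rho_\nu(x)=\rho_\si(x)\sum_\ell P_\ell(x)\|\nu_\ell\|^2 .\]
Hence the series converges uniformly in $\nu\in\F(t,C)$ and locally uniformly in $x$, and it represents the density of $\Ga_\nu$. Each term is continuous in $x$ and weakly continuous in $\nu$.
\end{proof}

We now prove Theorem \ref{T1}. There is nothing to show when $d=2$, so let $d\geq3$. Put $p=d/2+1$ and fix $s\in(p,d)$. Let $m=2\lfloor d/2\rfloor$ and identify $\R^m\subs\R^d$ with $\mathbb C^{m/2}$. The maps $J_1y=y$ and $J_2y=iy$ satisfy the hypothesis of Lemma \ref{Llow}, since $2(d-p)=d-2<m$. Lemma \ref{Lcont} applies with $t=s-1>d/2$.

Let $z$ lie outside the exceptional set of Lemma \ref{Lsep}. There are measures $\nu^{(j)}\in\F_z(t,C_0)$ converging weakly to some $\tau\in\cP_p\cap\F(t,C_0)$. For any $\al\in(0,\pi)$, Lemmas \ref{Llow} and \ref{Lcont} give
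\begin{equation}\label{limit}
\lim_{j\to\infty}\rho_{\nu^{(j)}}(\cos\al)=\rho_\tau(\cos\al)\geq c\,\rho_\si(\cos\al)>0 .
\end{equation}
Thus for some $j$ the point $\cos\al$ belongs to the support of $\Ga_{\nu^{(j)}}$. That support lies in the compact set $\Ga(D_{z,n}\times D_{z,n})$ for some $n$. Hence there are $u,v\in D_z$ with $u\cdot v=\cos\al$. The points $z$ at which the conclusion fails therefore form a set of dimension at most $s$, and letting $s\downarrow p$ proves Theorem \ref{T1}.

\section{The configuration space of corners.}\label{S4}

The corner of a non-degenerate simplex $V$ is described by the point $G=\Ga(w_1,\ldots,w_k)\in\R^{\binom k2}$, where $w_i=\pi_{v_0}(v_i)$. Two tuples of unit vectors with the same image under $\Ga$ differ by an orthogonal map. So $E$ contains the corner of $V$ at $z$ if and only if $G\in\Ga(D_z\times\dots\times D_z)$.

The map $\Ga$ is a submersion at $(w_1,\ldots,w_k)$. Indeed, by linear independence one can choose tangent vectors $\dot w_i\perp w_i$ with arbitrary inner products $\dot w_i\cdot w_j$, $j\neq i$. Consequently
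\begin{equation}\label{subm}
\Ga_\si\ \text{dominates a positive multiple of Lebesgue measure near }G.
\end{equation}

The maps required in Lemma \ref{Llow} come from the classical Hurwitz--Radon construction. Consider the real algebra with anticommuting generators $e_2,\ldots,e_k$ satisfying $e_i^2=-1$. It has dimension $N=2^{k-1}$, and we declare its basis of monomials to be orthonormal. Left multiplication by $e_i$ permutes this basis up to signs, so it is orthogonal. Its square is $-I$, so it is also skew-symmetric, and by anticommutation so is multiplication by $e_ie_j$ for $i\neq j$. It follows that $y,e_2y,\ldots,e_ky$ are orthonormal whenever $|y|=1$. Taking $\lfloor d/N\rfloor$ orthogonal copies, we obtain maps $J_1,\ldots,J_k:\R^m\to\R^d$ as in Lemma \ref{Llow}, with
\begin{equation}\label{cliff}
m>d-2^{k-1}.
\end{equation}

\section{Proof of Theorem \ref{T2}.}\label{S5}

We record a standard $L^2$ estimate in the form used here and in the next two sections.

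\begin{lemma}\label{LL2}
Let $\mu$ be a finite measure on $B(0,1)$, let $|b|\leq1$, and let $R\geq1$. If $\omega$ is a measure on $B(0,R)$ which gives mass at most $a$ to every unit ball, then
\[\int|\wh{b\mu}|^2\,d\omega\ls a\,R^d\,\mu(\R^d)\,\sup_x\mu(B(x,1/R)).\]
\end{lemma}

\begin{proof}
If $\theta$ is a Schwartz function equal to $1$ on $B(0,1)$, then $\wh{b\mu}=\wh{b\mu}*\wh\theta$. By Cauchy--Schwarz, the left side is $\ls a\int|\wh{b\mu}(\xi)|^2(1+|\xi|/R)^{-2d}d\xi$. For $R'\geq R$, comparison with a Gaussian gives
\[\int_{|\xi|\leq R'}|\wh{b\mu}|^2d\xi\ls R'^d\iint e^{-\pi R'^2|x-y|^2}d\mu(x)\,d\mu(y)\ls R'^d\mu(\R^d)\sup_x\mu(B(x,1/R)).\]
Now sum over $R'=2^lR$, $l\geq0$, with weights $2^{-2dl}$.
\end{proof}

\begin{lemma}\label{Lcont2}
Let $d/2+\binom k2<t\leq d-1$. For $\nu\in\F(t,C)$ the measure $\Ga_\nu$ has a continuous density $\rho_\nu$, and for each $G$ the map $\nu\mapsto\rho_\nu(G)$ is weakly continuous on $\F(t,C)$.
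\end{lemma}

\begin{proof}
We have
\[\wh{\Ga_\nu}(\eta)=\int e^{-2\pi i\sum_{j<l}\eta_{jl}u_j\cdot u_l}\,d\nu(u_1)\cdots d\nu(u_k).\]
Suppose that $L=|\eta_{jl}|\geq1$ is the largest entry of $\eta$, and fix all variables except $u_j$ and $u_l$. The remaining integral is at most $\int|\wh{b\nu}(\eta_{jl}u)|\,d\nu(u)$ in absolute value, for some $b$ with $|b|=1$. Apply Cauchy--Schwarz and Lemma \ref{LL2}, with $\omega$ the dilate of $\nu$ by $\eta_{jl}$ and $a\ls L^{-t}$. This gives
\[|\wh{\Ga_\nu}(\eta)|\ls(1+|\eta|)^{d/2-t},\]
which is integrable on $\R^{\binom k2}$. Both claims follow from Fourier inversion and dominated convergence.
\end{proof}

To prove Theorem \ref{T2}, put $p=(1-1/k)d+2^{k-1}$. We may assume $p<d$, and we fix $s\in(p,d)$. By \eqref{cliff} we have $k(d-p)=d-k2^{k-1}<m$, so Lemma \ref{Llow} applies. Since $2^{k-1}-1\geq\binom k2$, Lemma \ref{Lcont2} applies with $t=s-1$.

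Let $z$ lie outside the exceptional set of Lemma \ref{Lsep}, let $\nu^{(j)}\to\tau$ be as in Section 3, and let $G$ be the corner of a non-degenerate simplex. By Lemma \ref{Llow} and \eqref{subm} we have $\rho_\tau(G)>0$. As in \eqref{limit}, it follows that $\rho_{\nu^{(j)}}(G)>0$ for some $j$, and so $G\in\Ga(D_{z,n}\times\dots\times D_{z,n})$ for some $n$. Letting $s\downarrow p$ proves Theorem \ref{T2}.

\section{Proof of Theorem \ref{T3}.}

The case $d=2$ is contained in \eqref{old}, so let $d\geq3$. We use the following theorem of Ren \cite[Theorem 1.1]{Ren}, which extends work of Orponen, Shmerkin and Wang \cite{OSW}.

\smallskip
\emph{Let $1\leq k\leq d-1$, and let $X,Y\subs\R^d$ be Borel sets of dimension at most $k$. If $X$ is not contained in an affine $k$-plane, then}
\begin{equation}\label{ren}
\sup_{z\in X}\ \dim\pi_z(Y\setminus\{z\})\geq\min\{\dim X,\dim Y\}.
\end{equation}

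This provides many directions at a point $z$. The following lemma provides a second point on a hyperplane through $z$ orthogonal to one of them. When $\nu_z$ does not depend on $z$, it is in the spirit of Falconer's estimate for exceptional projections \cite{Fa82}. We need to allow arbitrary dependence on $z$.

\begin{lemma}\label{Lhyp}
Let $F\subs\R^d$ be compact with $\dim F>d/2$, and let $z\mapsto\nu_z$ be a Borel map from $F$ to $\F(d/2,C_1)$. Then there are distinct $z,w\in F$ and $u\in\supp\nu_z$ with $u\cdot(w-z)=0$.
\end{lemma}

We first deduce the theorem. Passing to a compact subset \cite[Theorem 8.13]{Mattila}, we may assume that $d/2<\dim E<d-1$ and that $k-1<\dim E<k$ for an integer $k$. Then $2\leq k\leq d-1$. If $E$ meets some $k$-plane in a set of dimension greater than $k-1$, we are done by the first bound in \eqref{old}, applied in that plane. Assume that it does not.

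For positive integers $n,C_1$, let $F_{n,C_1}$ be the set of $z\in E$ such that $D_{z,n}$ supports a measure in $\F(d/2,C_1)$. These sets are compact by \eqref{graph}. Let $X$ be the complement of their union in $E$. By Frostman's lemma, $\dim D_z\leq d/2$ for all $z\in X$. If $\dim X=\dim E$, then $X$ lies in no $k$-plane, and \eqref{ren} with $Y=E$ gives a contradiction. Hence $\dim X<\dim E$, and some $F=F_{n,C_1}$ has dimension greater than $d/2$.

The compact set \eqref{graph} has a Borel section $z\mapsto\nu_z$ over $F$. Lemma \ref{Lhyp} gives distinct $z,w\in E$ and $u\in D_z$ with $u\perp w-z$. Writing $u=\pi_z(y)$ with $y\in E$, we see that $y,z,w$ form a right angle at $z$. The lower bound $C(d,\pi/2)\geq d/2$ is M\'ath\'e's. This proves Theorem \ref{T3}, given Lemma \ref{Lhyp}.

\smallskip
Fix an even Schwartz function $\chi\geq0$ on $\R$ with $\int\chi=1$, $\chi>0$ on $[-1,1]$ and $\supp\wh\chi\subs[-1,1]$. Put $\chi_\de(x)=\de^{-1}\chi(x/\de)$ and
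\[A_\de\mu(u,q)=\int\chi_\de(u\cdot w-q)\,d\mu(w),\]
a smoothed integral of $\mu$ over the hyperplane $\{w:u\cdot w=q\}$. The following estimate is proved in Section \ref{S7}.

\begin{lemma}\label{Ltail}
Let $d/2<s<d$, let $\mu$ be a probability measure on $B(0,1)$ satisfying \eqref{frost}, and let $z\mapsto\nu_z\in\F(d/2,C_1)$ be Borel. Put $d\PP(z,u)=d\nu_z(u)\,d\mu(z)$, and let $\mu_1,\ldots,\mu_n$ be measures with $0\leq\mu_a\leq\mu$. There are $\kappa=\kappa(d,s)>0$ and $C_2=C_2(d,s,C_1,n)$ such that, outside a set of $\PP$-measure at most $1/5$,
\[|A_{\de'}\mu_a(u,u\cdot z)-A_\de\mu_a(u,u\cdot z)|\leq C_2\,\de^\kappa\]
for all $a$ and all dyadic $\de'\leq\de\leq1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Lhyp}]
Fix $s$ with $d/2<s<\dim F$. We will choose small constants $c,r,\de,\eta$, in this order, depending only on $d,s,C_1$.

By compactness, $\F(d/2,C_1)$ is a finite union of Borel sets of diameter at most $\eta$ in the Wasserstein metric. So there are a Borel set $F'\subs F$ with $\dim F'>s$ and a measure $\nu\in\F(d/2,C_1)$ such that
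\begin{equation}\label{wass}
\Big|\int f\,d\nu_z-\int f\,d\nu\Big|\leq\eta\,\mathrm{Lip}(f)\qquad\text{for all }z\in F'\text{ and all Lipschitz }f.
\end{equation}
Take the measure $\mu$ on $F'$ given by Lemma \ref{Lnorm}; the rescaling does not affect the conclusion. Define $\PP$ as in Lemma \ref{Ltail}. For $\mu'\leq\mu$ and $|z|\leq1$, the function $u\mapsto A_\de\mu'(u,u\cdot z)$ has Lipschitz constant $O(\de^{-2})$.

Fix $u$ and cover $[-1,1]$ by $O(1/\de)$ disjoint intervals $I$ of length $\de$. If $u\cdot z\in I$, then $A_\de\mu(u,u\cdot z)\gtrsim\de^{-1}\mu\{w:u\cdot w\in I\}$. Hence
\[\mu\{z:\ A_\de\mu(u,u\cdot z)\leq2c\}\ls c,\]
and we fix $c$ so that the left side is at most $1/10$. Integrate in $d\nu(u)$, and apply \eqref{wass} to a Lipschitz cut-off of $A_\de\mu(u,u\cdot z)$ between the levels $c$ and $2c$. If $\eta$ is small in terms of $c$ and $\de$, we obtain
\begin{equation}\label{total}
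\PP\{A_\de\mu(u,u\cdot z)\leq c\}\leq1/5 .
\end{equation}

Next we remove the points close to $z$. Partition $\R^d$ into a grid of cubes $Q$ of side $r$. Let $Q(z)$ be the cube containing $z$, let $3Q$ be the union of $Q$ and its neighbors, and let $\mu_B$ denote the restriction of $\mu$ to $B$. By Fourier inversion and $|\wh\chi|\leq1$,
\[\iint A_\de\mu_{3Q(z)}(u,u\cdot z)\,d\nu(u)\,d\mu(z)\ls\sum_Q\int_S\int_\R|\wh{\mu_Q}(\rho u)|^2\,d\rho\,d\nu(u).\]
For $L\geq1$, the image under $(\rho,u)\mapsto\rho u$ of the part of $d\rho\,d\nu$ with $L\leq|\rho|\leq2L$ gives mass $O(L^{-d/2})$ to each unit ball. By Lemma \ref{LL2}, this range contributes $O(L^{d/2}\min(L^{-s},r^s))$ to the right side. The range $|\rho|\leq1$ contributes $O(r^s)$. The total is $O(r^{s-d/2})$, uniformly in $\de$, and we fix $r$ so that it is at most $c/20$. By \eqref{wass} and Markov's inequality, for small $\eta$,
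\begin{equation}\label{near}
\PP\{A_\de\mu_{3Q(z)}(u,u\cdot z)\geq c/2\}\leq1/5 .
\end{equation}

Apply Lemma \ref{Ltail} to the $O(r^{-d})$ measures $\mu-\mu_{3Q}$, where $Q$ meets $B(0,1)$, and fix a dyadic $\de$ with $C_2\de^\kappa\leq c/4$. Finally fix $\eta$ so that \eqref{total} and \eqref{near} hold. Then, on a set of $\PP$-measure at least $2/5$,
\[A_{\de'}(\mu-\mu_{3Q(z)})(u,u\cdot z)\geq c/4\qquad\text{for all dyadic }\de'\leq\de .\]
Choose such a pair with $z\in\supp\mu$ and $u\in\supp\nu_z$. If the compact support of $\mu-\mu_{3Q(z)}$ missed the hyperplane $z+u^\perp$, the left side would tend to $0$ with $\de'$. So this support contains a point $w$ of the hyperplane, and $|w-z|\geq r$.
\end{proof}

\section{Measures on families of hyperplanes.}\label{S7}

It remains to prove Lemma \ref{Ltail}. Put $\mu_0=\mu$ and $\kappa=\min\{\frac14(s-\frac d2),\frac12\}$. In this section constants may also depend on $n$.

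Let $\psi$ be an even Schwartz function on $\R$ with $\wh\psi=1$ on $[-1,1]$ and $\supp\wh\psi\subs[-2,2]$. Put $g_0=\psi$ and $g_j(x)=2^j\psi(2^jx)-2^{j-1}\psi(2^{j-1}x)$ for $j\geq1$. For $X=(u,q)\in\R^d\times\R$ and $0\leq a\leq n$, define
\[F_{j,a}(X)=\int g_j(u\cdot w-q)\,d\mu_a(w).\]
With convolution taken in the variable $q$, we have
\begin{equation}\label{LP}
A_{2^{-i}}\mu_a=\sum_{j\leq i}\chi_{2^{-i}}*F_{j,a}.
\end{equation}
We control the pieces by the local averages
\[M_j(X)^2=\sum_{a=0}^n\int_{\R^{d+1}}|F_{j,a}(Y)|^2\,\frac{2^{j(d+1)}}{(1+2^j|X-Y|)^{2d+2}}\,dY.\]
Clearly $M_0\ls1$, and
\begin{equation}\label{slow}
M_j(X')\leq(1+2^j|X-X'|)^{d+1}M_j(X).
\end{equation}
Since $\mu_a$ is supported in $B(0,1)$, the Fourier transform of $F_{j,a}$ on $\R^{d+1}$ is supported in $B(0,2^{j+2})$. So $F_{j,a}$ is reproduced by convolution with a Schwartz kernel at scale $2^{-j}$, and Cauchy--Schwarz gives $|F_{j,a}|+2^{-j}|\partial_qF_{j,a}|\ls M_j$. Combined with \eqref{slow}, this shows that for $\de\leq2^{-j}$,
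\begin{equation}\label{point}
|\chi_\de*F_{j,a}|\ls M_j,\qquad\qquad|\chi_\de*F_{j,a}-F_{j,a}|\ls2^j\de\,M_j .
\end{equation}

We claim that for $j\geq1$,
\begin{equation}\label{ML2}
\int_S\int_\R M_j(u,q)^2\,dq\,d\si(u)\ls2^{-j(s-1)}.
\end{equation}
Integrating the kernel over $S\times\R$ and using Plancherel's theorem in $q$, we bound the left side by a constant times
\[\sum_a\int_{\R^d}\frac{2^j}{(1+2^j\,||v|-1|)^{d+2}}\int_{2^{j-1}\leq|\rho|\leq2^{j+1}}|\wh{\mu_a}(\rho v)|^2\,d\rho\,dv .\]
On each sphere $|v|=\la$ with $1/2\leq\la\leq2$, the average of the inner integral is
\[\ls2^{-j(d-1)}\int_{|\xi|\leq2^{j+2}}|\wh{\mu_a}(\xi)|^2d\xi\ls2^{-j(s-1)},\]
by Lemma \ref{LL2}. For the other $v$ the inner integral is $O(2^j)$, and they contribute $O(2^{-jd})$. This proves \eqref{ML2}.

Let $K\geq\sup M_0$ be a large constant. For $j\geq1$, let $\mathcal B_j$ be the set of $X\in S\times\R$ for which $j$ is the first index with $M_j(X)>K2^{-\kappa j}$. The reason for stopping at the first index is that the corresponding slab cannot be heavy. If $(u,q)\in\mathcal B_j$, then \eqref{LP} and \eqref{point} give $A_{2^{1-j}}\mu(u,q)\ls K$, and hence
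\begin{equation}\label{slab}
\mu\{z:\ |u\cdot z-q|\leq2^{1-j}\}\ls K2^{-j}.
\end{equation}

Take a maximal $2^{-j}$-separated subset of $\mathcal B_j$. By \eqref{slow} and \eqref{ML2}, it has
\[\ls K^{-2}\,2^{2\kappa j}\,2^{jd}\,2^{-j(s-1)}\]
elements. If $(u',u'\cdot z)$ is within $2^{-j}$ of one of them, say $(u,q)$, and $|z|\leq1$, then $|u'-u|\leq2^{-j}$ and $z$ lies in the slab \eqref{slab}. As $\nu_z\in\F(d/2,C_1)$, this event has $\PP$-measure $O(K2^{-j}2^{-jd/2})$. Therefore
\[\PP\{(z,u):\ (u,u\cdot z)\in\mathcal B_j\}\ls K^{-1}\,2^{-j(s-d/2-2\kappa)}.\]
These bounds are summable in $j$, and we fix $K$ so that their sum is at most $1/5$.

For all remaining pairs, $M_j(u,u\cdot z)\leq K2^{-\kappa j}$ for every $j\geq0$. By \eqref{LP} and \eqref{point}, for $i'\geq i$,
\[|A_{2^{-i'}}\mu_a-A_{2^{-i}}\mu_a|(u,u\cdot z)\ls K\sum_{j\leq i}2^{j-i}2^{-\kappa j}+K\sum_{j>i}2^{-\kappa j}\ls K2^{-\kappa i}.\]
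This proves Lemma \ref{Ltail}. \qed

\end{document}
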